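\documentclass[12pt,leqno]{article}
\usepackage{amsfonts,amssymb,amsmath,amsthm}
\newtheorem{theorem}{{\sc Theorem}}
\newtheorem*{thmA}{{\sc Theorem A}}
\newtheorem*{thmB}{{\sc Theorem B}}
\newtheorem*{corollary}{{\sc Corollary}}
\newtheorem{lemma}{Lemma}
\def\RR{\mathbb{R}}
\def\NN{\mathbb{N}}
\def\cB{\mathcal{B}}
\def\cE{\mathcal{E}}
\def\cV{\mathcal{V}}
\def\eps{\varepsilon}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}
\newcommand{\Ent}{\operatorname{Ent}}
\newcounter{mysection}
\newcommand{\mysection}[1]{\refstepcounter{mysection}\par\bigskip{\bf\arabic{mysection}.\,\,#1.} }

\begin{document}

\begin{center}
{\large\bf Bernik's theorem for polynomials of unbounded degree}%
\footnote{{\it Key words and phrases}\/: metric Diophantine approximation,
Mahler's problem, transcendence measure, entropy.
{\it Mathematics Subject Classification}\/: 11J83, 11J82, 11K60.}
\end{center}
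\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\mysection{Introduction}
We write $\#S$ for the cardinality and $|S|$ for the Lebesgue measure of a
set $S$. For a polynomial $P$, the height $H(P)$ is the largest modulus of a
coefficient, $M(P)$ is the Mahler measure, and $P^{[i]}=P^{(i)}/i!$. Let $P_n$
consist of the integral polynomials of degree $\le n$, and $P_n(H)$ of those
among them with height exactly $H$. Thus
$\#P_n(H)=(2H+1)^{n+1}-(2H-1)^{n+1}$. Let $\cB(N,H)$ consist of the integral
polynomials of degree $<N$ and height $\le H$. Logarithms are to base $2$,
$\|\cdot\|$ is the maximum norm, and $\ll$, $\asymp$ have their usual meaning.

\smallskip
{\bf Fixed degree.}
Sprind\v{z}uk \cite{Spr} proved Mahler's conjecture that, for fixed $n$ and
$w>n$, almost every real $x$ satisfies $|P(x)|<H(P)^{-w}$ for only finitely
many $P\in P_n$. A.~Baker \cite{Bak} conjectured the exact convergence
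criterion. Bernik \cite{Bernik} proved it for monotonic error functions, and
Beresnevich removed the monotonicity.

\begin{thmA}[{\cite[Theorem 1]{Ber05}}]
Fix $n\ge1$ and let $\psi>0$ satisfy $\sum_H H^{n-1}\psi(H)<\infty$. Then for
almost all real $x$ only finitely many $P\in P_n$ satisfy
$|P(x)|<\psi(H(P))$.
\end{thmA}

For monotonic $\psi$ the convergence of the series is also necessary
\cite{Ber99}.

\smallskip
{\bf Unbounded degree.}
Theorem A does not say how the finite set of solutions depends on $n$, whereas
a transcendence measure has to hold for all degrees and heights at once. The
metric problem in this form goes back to Sprind\v{z}uk's classification of
transcendental numbers; see \cite[Chapter 8]{Bug}. After work of Chudnovsky
\cite{Chu} and Amou \cite{Amou}, the best published estimate that I know is
that of Amou and Bugeaud \cite{AB}. For almost all $x$ it has the shape
$$
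\log|P(x)|\ge-(2+\eps)\,n\log H-O(n\log n),
$$
while a count of polynomials predicts $|P(x)|$ to be at least about
$(2H+1)^{-n}$. For $H=1$ and $x$ in an interval of transversality, a bound of
the predicted size is due to Benjamini and Solomyak \cite{BS}. We show that the
exact criterion of Theorem A holds in all degrees simultaneously.

\begin{theorem}\label{t1}
Let $\Psi:\NN^2\to[0,\infty)$ be any function such that
\begin{equation}\label{sum}
\sum_{n=1}^\infty\sum_{H=1}^\infty\frac{\#P_n(H)}{H}\,\Psi(n,H)<\infty .
\end{equation}
Then for almost all $x\in\RR$ the solutions $(n,H,P)$ of
\begin{equation}\label{main}
|P(x)|<\Psi(n,H)\max(1,|x|)^n,\qquad P\in P_n(H),
\end{equation}
have bounded height. More precisely, every compact
$I\subset\RR\setminus\{0,\pm1\}$ has a constant $H_0$, independent of $\Psi$,
such that for almost all $x\in I$ there are only finitely many solutions with
$H\ge H_0$.
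\end{theorem}

No monotonicity is assumed in either variable, and {\rm(\ref{sum})} contains no
extra factor depending on $n$. Some restriction on the height is needed, as
$P=X^n$ shows when $|x|<1/3$.

\begin{corollary}
For almost all $x\in\RR$ and every $\eps>0$ there are $H_1$ and $C_1$ such that
$$
|P(x)|\ge(2H+1)^{-n}\,n^{-3}(\log H)^{-1-\eps}
\qquad(n\ge1,\ H\ge H_1,\ P\in P_n(H)),
$$
and $|P(x)|\ge C_1^{-n}H^{-n}(\log2H)^{-1-\eps}$ for all $n,H\ge1$ and
$P\in P_n(H)$.
\end{corollary}

The first bound follows from $\#P_n(H)\le2(n+1)(2H+1)^n$, and the second from
the first applied to a fixed multiple of $P$. The second bound is optimal apart
from the value of $C_1$. Indeed, for $|x|<1$ the box principle gives a non-zero
$P\in\cB(n+1,H)$ with $|P(x)|\ll_x(H+1)^{-n}$, and $\eps=0$ is excluded by
\cite{Ber99}.

Most of the work goes into the following statement about nearly double roots.

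\begin{theorem}\label{t2}
Let $\theta>1/3$ and let $I\subset(0,1)$ be a compact interval. There are $N_0$
and $H_0$ such that, for almost all $x\in I$, the system
\begin{equation}\label{sys}
|V(x)|\le H^{-2\theta N},\qquad |V'(x)|\le H^{-\theta N},\qquad
0\ne V\in\cB(N,H),
\end{equation}
is soluble for only finitely many pairs of integers $N\ge N_0$, $H\ge H_0$.
\end{theorem}

By the box principle the number $1/3$ is sharp. For fixed $N$, statements of
this kind follow from \cite[Theorem 1.4]{BKM}, which rests on the
non-divergence method of Kleinbock and Margulis \cite{KM}. The constants and
exponents in that method deteriorate with $N$. We use an entropy argument
instead, in which the degree plays almost no part.

\mysection{Subcases of Theorem~\ref{t1}}\label{s2}
The maps $P(X)\mapsto P(-X)$ and $P(X)\mapsto X^nP(1/X)$ permute $P_n(H)$. They
carry solutions of (\ref{main}) at $x$ to solutions at $-x$ and $1/x$. So we
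may assume that $I$ is a compact interval in $(0,1)$.

In \S\S\ref{s2}--\ref{s5} put $\theta=2/5$, and take $N_0\ge100$ and
$H_0\ge2^{50}$ as in Theorem~\ref{t2}. For $B\ge1$ let $G_B$ be the set of
$x\in I$ for which (\ref{sys}) is insoluble whenever $N\ge N_0$, $H\ge H_0$ and
$N\log H\ge B$. The sets $G_B$ exhaust almost all of $I$, so it is enough to
treat one set $G=G_B$. Implied constants may depend on $I$ and $B$.

Theorem A covers the degrees $n<N_0$. Let therefore $n\ge N_0$ and $H\ge H_0$,
and write $N=n+1$, $\Psi=\Psi(n,H)$. Since $\#P_n(H)\ge H^n$ and (\ref{sum})
holds, we may discard finitely many pairs $(n,H)$ and assume that
\begin{equation}\label{psi}
N\log H\ge B,\qquad \Psi\le H^{1-n}\le\tfrac14H^{-2\theta N-1}.
\end{equation}
Let $\kappa$ be a small power of $2$, to be fixed in \S\ref{s4}. We call the
derivative of a solution of (\ref{main}) {\sl big}, {\sl medium}\/ or
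{\sl small}\/ according as
$$
|P'(x)|\ge\kappa H,\qquad H^{-\theta N}<|P'(x)|<\kappa H,\qquad\text{or}\qquad
|P'(x)|\le H^{-\theta N}.
$$
By the Borel--Cantelli Lemma it suffices to show, in each case, that the
$x\in G$ having such a solution with given $(n,H)$ form a set of measure
$\ll\#P_n(H)\Psi/H$.

\mysection{The case of a big derivative}\label{s3}
Choose $A\ge1$ so that $|P'|,|P''|\le AH(P)$ on $I$ for every polynomial $P$.
For a power of two $\eta\le A$, let $E(\eta)$ be the set of $x\in G$ at which
some $P\in P_n(H)$ satisfies (\ref{main}) and $\eta H\le|P'(x)|<2\eta H$.

Divide $I$ into $\ll1/\eta$ intervals $J$ of length at most $\eta/2A$. If $P$
contributes a point of $J$ to $E(\eta)$, then throughout $J$
\begin{equation}\label{onJ}
\tfrac12\eta H\le|P'|\le3\eta H,\qquad |P|\le\Psi+2\eta^2H .
\end{equation}
Hence its whole contribution in $J$ has measure at most $4\Psi/(\eta H)$. If at
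most $\nu$ polynomials contribute in each $J$, we obtain
\begin{equation}\label{Eeta}
|E(\eta)|\ll\nu\,\eta^{-2}\,\Psi/H .
\end{equation}
For $\eta\ge\kappa$ take $\nu=\#P_n(H)$. There are $\ll1$ such $\eta$, so this
settles the case of a big derivative.

\mysection{The case of a medium derivative}\label{s4}
Now $\frac12H^{-\theta N-1}\le\eta\le\kappa$, and so $\Psi\le\eta^2H$ by
(\ref{psi}).

\begin{lemma}\label{l1}
If $\kappa$ is small enough in terms of $N_0,H_0,B$, then for every $x\in G$ at
most $\eta^{11/5}\#P_n(H)$ polynomials $P\in P_n(H)$ satisfy
\begin{equation}\label{flat}
|P(x)|\le3\eta^2H,\qquad|P'(x)|\le3\eta H .
\end{equation}
\end{lemma}

\begin{proof}
We first find integers $m,h$ with
\begin{equation}\label{mh}
N_0\le m\le N,\qquad H_0\le h\le H,\qquad
h^{-\theta m-3}\le\eta\le h^{-\theta m-2}.
\end{equation}
If $\eta\le H^{-\theta N_0-2}$, take $h=H$ and the largest $m$ with
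$\eta\le H^{-\theta m-2}$. Otherwise take $m=N_0$ and
$h=\lfloor\eta^{-1/(\theta m+2)}\rfloor$, which is large when $\kappa$ is
small. In both cases $m\log h\ge\log(1/\eta)\ge B$, provided $\kappa\le2^{-B}$.

Partition $P_n(H)$ according to the largest index $k$ for which the coefficient
of $X^k$ is $\pm H$, and according to the sign of that coefficient. Each part
$\mathcal F$ is a product of intervals of integers. The $k$th interval is a
point, and the others have at least $H$ elements. Let
$\mathcal A\subset\mathcal F$ be defined by (\ref{flat}). Put
$d=\lfloor H/h\rfloor$, and let $\mathcal T$ consist of the polynomials of
degree $<m$ with coefficients in $\{0,d,\dots,hd\}$.

Suppose that two different translates of $\mathcal A$ by elements of
$\mathcal T$ meet. Then some non-zero $V\in\cB(m,h)$ has
$|V(x)|\le12h\eta^2$ and $|V'(x)|\le12h\eta$. By (\ref{mh}) this $V$ solves
(\ref{sys}) for the pair $(m,h)$, which is impossible for $x\in G$. Therefore
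$$
(h+1)^m\,\#\mathcal A\le\#(\mathcal F+\mathcal T)\le2^m(h+1)\,\#\mathcal F .
$$
As $m\ge100$ and $h\ge2^{50}$, this gives
$\#\mathcal A/\#\mathcal F\le h^{-0.97m}$. Since $\eta\ge h^{-0.43m}$, the
ratio is at most $\eta^{11/5}$.
\end{proof}

If an interval $J$ meets $E(\eta)$, apply Lemma~\ref{l1} at a point of
$J\cap G$ and use (\ref{onJ}). Then (\ref{Eeta}) gives
$|E(\eta)|\ll\eta^{1/5}\#P_n(H)\Psi/H$. Summing over $\eta$ settles the case of
a medium derivative.

\mysection{The case of a small derivative}\label{s5}
By (\ref{psi}), a solution with a small derivative solves (\ref{sys}). For
$x\in G$ there is none. Thus Theorem~\ref{t1} follows from Theorem~\ref{t2},
which is proved in the next three sections.

The plan is as follows. A random polynomial $P$ with $N$ coefficients of size
$2^t$ has entropy about $Nt$. Record the numbers $P^{[i]}(x)$, $i<K$, to within
$2^{iw-a}$. Such a record has about $\sum_{i<K}(a-iw)$ binary digits. In
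\S\ref{s7} we find one scale $w$, with $K$ large, at which a record of little
more than $Nt$ digits determines $P$. The inequality of \S\ref{s6} allows us to
increase $w$ and lower $K$, keeping the number of digits fixed and losing
almost no entropy. In \S\ref{s8} we deduce that few polynomials are very small
near a typical point, and then that none solves (\ref{sys}).

\mysection{An entropy inequality}\label{s6}
For a bounded random vector $Y$ let $\Ent(Y)$ be the Shannon entropy of its
coordinatewise integer part $\lfloor Y\rfloor$. Let $\Ent(Y'|Y)$ be the
conditional entropy of $\lfloor Y'\rfloor$ given $\lfloor Y\rfloor$. If
$Y'\in\RR^k$, and each coordinate of $Y'$ varies by at most $D$ once
$\lfloor Y\rfloor$ is fixed, then
\begin{equation}\label{comp}
\Ent(Y')-\Ent(Y)\le\Ent(Y'|Y)\le k\log(D+2).
\end{equation}
From now on $C$ denotes absolute constants, not always the same. We identify a
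polynomial of degree $<K$ with its vector of coefficients.

\begin{lemma}\label{l2}
Let $K,T\ge1$ be integers and $L=T^3$. There is a probability measure
$\mu_{K,T}$ on $[0,2K^3]$ such that every random real polynomial $Y$ of degree
$<K$ taking finitely many values satisfies
$$
\int\Ent\Big(\big(2^{(\frac{K-1}2-i)L}\,Y^{[i]}(y)\big)_{i<K}\Big)\,
d\mu_{K,T}(y)\ \ge\ \Ent(Y)-K^CT^2 .
$$
\end{lemma}

Steps 1 and 2 of the proof are an entropy form, with explicit dependence on
$K$, of the subcritical projection and multislicing estimates of B\'enard and
He \cite{BH1,BH2}; see also Lin \cite{Lin}. The passage from a Brascamp--Lieb
inequality to entropy is that of Carlen and Cordero-Erausquin \cite{CC}. We
need the finiteness criterion of \cite{BCCT}, together with the bound on the
constant from \cite[\S1.2]{GGOW}.

\begin{thmB}
Let $B_1,\dots,B_r$ be integral $m\times K$ matrices of rank $m$ and of total
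binary length $b$. Let $p=K/(mr)$, and suppose that
$\dim W\le p\sum_j\dim B_jW$ for every subspace $W\subset\RR^K$. Then for all
probability densities $f_j$ on $\RR^m$
$$
\int_{\RR^K}\prod_jf_j(B_jz)^p\,dz\le\exp\big(O(b\log(bmr))\big).
$$
\end{thmB}

\begin{proof}[Proof of Lemma~\ref{l2}]
The case $K=1$ is trivial, so let $K\ge2$ and $r=K^3$. Write $\mathbb E_y$ for
the average over $y\in\{0,\dots,r-1\}$. The map $U_y:Y\mapsto(Y^{[i]}(y))_{i<K}$
and its inverse have integral matrices with entries at most $(2r)^K$ in
modulus. Let $B_{y,m}$ consist of the first $m$ rows of $U_y$.

{\it Step 1.} We claim that for $1\le m<K$
\begin{equation}\label{st1}
\mathbb E_y\Ent(B_{y,m}Y)\ge\frac mK\Ent(Y)-K^C .
\end{equation}
Let $W$ be a space of polynomials of degree $<K$, of dimension $d$ with
$0<d<K$. Its Wronskian is non-zero and has degree at most $d(K-d)\le r/K$. Away
from the zeros of the Wronskian, $\dim B_{y,m}W=\min(m,d)$. Hence
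$$
\mathbb E_y\dim B_{y,m}W\ge(1-1/K)\min(m,d)\ge md/K .
$$
For $d=0$ and $d=K$ the two ends of this inequality are equal. So Theorem B
applies, with $b\le K^C$.

Let $Y^*$ be $\lfloor Y\rfloor$ plus an independent uniform point of $[0,1)^K$.
Let $f$ and $f_y$ be the densities of $Y^*$ and $B_{y,m}Y^*$, and let
$\mathsf h$ denote differential entropy. By Jensen's inequality and Theorem B,
$$
\mathsf h(Y^*)-p\sum_y\mathsf h(B_{y,m}Y^*)
=\mathbb E\log\frac{\prod_yf_y(B_{y,m}Y^*)^p}{f(Y^*)}\le K^C .
$$
Here $\mathsf h(Y^*)=\Ent(Y)$, and by (\ref{comp})
$$
\mathsf h(B_{y,m}Y^*)\le\Ent(B_{y,m}Y^*)\le\Ent(B_{y,m}Y)+K^C .
$$
This proves (\ref{st1}).

{\it Step 2.} Let $g_yY$ be the polynomial $Y(y+2^{-T}Z)$ in the variable $Z$.
We claim that for all real $a$
\begin{equation}\label{st2}
\mathbb E_y\Ent(2^ag_yY)\ge\frac1K\sum_{l<K}\Ent(2^{a-lT}Y)-K^C .
\end{equation}
For $0\le l<K$ put $Y_l=2^{a-lT}Y$ and
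$R_l=(2^{a-\max(i,l)T}Y^{[i]}(y))_{i<K}$. Then $R_0=2^ag_yY$ and
$R_{K-1}=U_yY_{K-1}$. Since $\lfloor R_{l-1}\rfloor$ determines
$\lfloor R_l\rfloor$,
$$
\Ent(R_0)=\Ent(R_{K-1})+\sum_{l=1}^{K-1}\Ent(R_{l-1}|R_l).
$$
The first term is at least $\Ent(Y_{K-1})-K^C$ by (\ref{comp}). The first $l$
coordinates of $R_{l-1}$ form $B_{y,l}Y_{l-1}$, and $\lfloor U_yY_l\rfloor$
determines $\lfloor R_l\rfloor$. Using (\ref{comp}) again, we get
$$
\Ent(R_{l-1}|R_l)\ge\Ent(B_{y,l}Y_{l-1}|U_yY_l)
\ge\Ent(B_{y,l}Y_{l-1}|Y_l)-K^C .
$$
Apply (\ref{st1}) to the laws of $Y_{l-1}$ conditioned on $\lfloor Y_l\rfloor$.
It shows that the average over $y$ of the right-hand side is at least
$\frac lK(\Ent(Y_{l-1})-\Ent(Y_l))-K^C$. Summing over $l$ gives (\ref{st2}).

{\it Step 3.} Apply (\ref{st2}) $T^2$ times, with independent $y_1,y_2,\dots$
and with $a=(K-1)L/2$. The composite of the maps $g_{y_j}$ sends $Y$ to
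$Y(y+2^{-L}Z)$, where $y=\sum_j2^{-(j-1)T}y_j$. Let $\mu_{K,T}$ be the law of
$y$. The integral in the lemma is then at least
$\mathbb E\,\Ent(2^{\zeta}Y)-T^2K^C$. Here $\zeta=a-T\sum_jl_j$, and the $T^2$
variables $l_j$ are independent and uniform on $\{0,\dots,K-1\}$.

The variable $\zeta$ has mean $0$ and standard deviation at most $KT^2$. By
(\ref{comp}), $\Ent(2^\zeta Y)\ge\Ent(Y)-K(|\zeta|+2)$, and the lemma follows.
\end{proof}

\mysection{The initial scale}\label{s7}
We return to a general $\theta>1/3$. Since $\theta$ may be decreased slightly,
it suffices to prove Theorem~\ref{t2} for $H=2^t$ with $t$ an integer. Fix
$\eps>0$, small in terms of $\theta$ only. After splitting $I$ into finitely
many pieces, we may assume that $I$ lies in the interior of an interval
$I^*=[\xi,\xi']\subset(0,1)$, and that for some $R\in(\xi',1)$
$$
\lambda:=\log(1/\xi)\le(1+\eps)\lambda',\qquad\text{where }
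\lambda':=\log(R/\xi').
$$
Implied constants now depend on $\theta,\eps,I,I^*,R$. We assume throughout
that $N\ge N_0$ and $t\ge t_0$, where $N_0$ and $t_0$ are sufficiently large in
terms of these data. Put
$$
Q=Nt,\quad t_1=\lceil(1+\eps)t\rceil,\quad T=\lceil Q^{1/6}\rceil,\quad
L=T^3,\quad\Delta=t_1+Q^{2/3},
$$
and $\cV=\cB(N,2^{t_1})\setminus\{0\}$. With $c=-\log(1-\xi')$ we have
\begin{equation}\label{cauchy}
|V^{[i]}(x)|\le2^{t_1+c(i+1)}\qquad(V\in\cV,\ x\in I^*,\ i\ge0).
\end{equation}
The smallness of $V$ near $x$ at the scale $2^{-w}$ will be measured by
$$
\ell_V(x,w)=\min_{i\ge0}\big(iw-\log|V^{[i]}(x)|\big).
$$
This is a concave non-decreasing function of $w$.

\begin{lemma}\label{l3}
There are numbers $u,w_0,a_0$ and an integer $K_0$ with
$$
1\le u\le\min(t,\log^2N),\quad w_0\asymp Q/u^2,\quad a_0\asymp Q/u,\quad
K_0\asymp u,
$$
$w_0\le Q/3$ and $2\le K_0\le\lceil(a_0+\Delta)/w_0\rceil$, and there is a set
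$\cE\subset I^*$ with $|\cE|\le Q^{-3}$, such that the following hold.

{\rm(i)} $\sum_{i<K_0}(a_0+\Delta-iw_0)\le(1+C\eps)Q$.

{\rm(ii)} $\max_{i<K_0}2^{a_0-iw_0}|V^{[i]}(x)|\ge1$ for all $V\in\cV$ and
$x\in I^*\setminus\cE$.

{\rm(iii)} Put $\rho=2K_0^3+1$. Either $K_0w_0\ge a_0+\Delta$, or for all
$V\in\cV$, $x\in I^*$ and $w\ge w_0$ the numbers $v_i=2^{-iw}V^{[i]}(x)$ satisfy
$$
\sum_{i\ge K_0}|v_i|\rho^i\le2^{-2K_0L}\max_{i<K_0}|v_i| .
$$
\end{lemma}

\begin{proof}[Proof when $t<\log^2N$]
We use a sharp form of the familiar bound for the number of zeros of a power
series with bounded integer coefficients. Take $u=t$, $\cE=\emptyset$ and
$$
K_0=K=\lceil(1+\eps)t_1/\lambda'\rceil,\qquad w_0=\eps\lambda N/K,\qquad
a_0=(1+2\eps)\lambda N .
$$
The stated size conditions hold, and (i) follows from
$K(a_0+\Delta)\le(1+C\eps)Q$.

Write $V=X^mV_1$ with $V_1(0)\ne0$. Let
$\varphi(z)=R(z+x/R)/(1+zx/R)$. This maps the unit disc onto the disc of radius
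$R$, with $\varphi(0)=x$ and $\varphi(-x/R)=0$. The Taylor coefficients $c_i$ of
$V_1\circ\varphi$ at $0$ are at most $2^{t_1}/(1-R)$ in modulus, and
$x/R\le2^{-\lambda'}$. By the choice of $K$,
$$
1\le|V_1(0)|\le\sum_{i<K}|c_i|+\tfrac12 .
$$
Since $|\varphi-x|\le2$, we have $|c_i|\le\sum_{l\le i}2^l|V_1^{[l]}(x)|$.
Therefore $\max_{l<K}|V_1^{[l]}(x)|\ge2^{-K}/2K$.

The $l$th Taylor coefficient of $X^{-m}$ at $x$ is at most $x^{-m}(N/\xi)^l$ in
modulus. Applied to $V_1=X^{-m}V$, this gives the first of the estimates
\begin{equation}\label{two}
\max_{i<K}|V^{[i]}(x)|\ge x^mN^{-3K},\qquad
|V^{[i]}(x)|\le x^m2^{t_1}N^{2i+1}\quad(i\ge0).
\end{equation}
The second is Cauchy's estimate on the circle $|z-x|=\xi/N$.

The first estimate implies (ii), because $x^m\ge2^{-\lambda N}$,
$Kw_0=\eps\lambda N$ and $3K\log N\le\eps\lambda N$. By both estimates, the
ratio of the sum in (iii) to $\max_{i<K}|v_i|$ is at most
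$2^{t_1+1-w}N^{5K+1}\rho^K$. This is less than $2^{-2KL}$, since
$w\gg N/\log^2N$ and $KL\ll N^{1/2}\log^3N$.
\end{proof}

\begin{proof}[Proof when $t\ge\log^2N$]
Fix $\sigma_0$ so that $\xi'+2^{-\sigma_0}\le R$ and
$2^{1-\sigma_0}\le(1-R)^3$. For a non-zero polynomial $F$ and $x\in I^*$, let
$k_F(x,\sigma)$ count the complex roots of $F$, with multiplicity, within
$2^{-\sigma_0-\sigma}$ of $x$. Put
$$
\Lambda_F(x,w)=\int_0^wk_F(x,\sigma)\,d\sigma .
$$
This quantity is additive over products and concave in $w$.

{\it Step 1: an inequality from the discriminant.} Let $F$ be integral, of
degree $n\ge1$ and without multiple roots. We claim that
\begin{equation}\label{disc}
\Lambda_F(x,w)^2/w-\Lambda_F(x,w)\le2n\log M(F)+n\log n .
\end{equation}
The argument is Mahler's \cite{Mah}. Let $\alpha_1,\dots,\alpha_k$ be the roots
within $2^{-\sigma_0}$ of $x$. We may assume $k\ge2$, as otherwise the left side
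is not positive. In the Vandermonde matrix of all the roots, replace the rows of
$\alpha_1,\dots,\alpha_k$ by their successive divided differences. The $i$th new
row has length at most $(1-R)^{-i}$. As the discriminant is a non-zero integer,
Hadamard's inequality gives
$$
1\le n^{n/2}M(F)^{n-1}(1-R)^{-k(k+1)/2}\prod_{i<j\le k}|\alpha_i-\alpha_j| .
$$
Now use $|\alpha_i-\alpha_j|\le2\max(|\alpha_i-x|,|\alpha_j-x|)$, the bound
$k(k+1)/2\le3\binom k2$ and the choice of $\sigma_0$. We obtain
$\int_0^\infty k_F(k_F-1)\,d\sigma\le2n\log M(F)+n\log n$. The Cauchy--Schwarz
inequality yields (\ref{disc}).

{\it Step 2: the set $\cE$.} Put $\omega=t^{2/3}$. Consider primitive
irreducible polynomials $D$, up to sign, of degree $e<N$ and with
$\log M(D)\le2t$. Attach to $D$ the integer
$\tau=\lceil\log M(D)\rceil+\lceil\log2N\rceil\le4t$. Let $\cE$ be the set of
$x\in I^*$ such that, for some such $D$ and some integer $w\ge1$,
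\begin{equation}\label{exc}
\Lambda_D(x,w)>(1+\eps)\sqrt{2we\tau}+e\omega .
\end{equation}
Given $x$ and $D$, take the least such $w$. Then $w>\omega$, and
$\Lambda_D(x,w)>\Lambda_D(x,w-1)$. So $D$ has a root within
$2^{-\sigma_0-w+1}$ of $x$.

Fix $e,\tau,w$ and put $w'=(1-\eps/4)w$. Divide $I^*$ into $\ll2^{w'}$ intervals
$J$ of length at most $2^{-\sigma_0-w'}$. Suppose that $D$ occurs with these
parameters for some $x\in J$, and let $x'$ be the midpoint of $J$. Then
$k_D(x',\sigma-1)\ge k_D(x,\sigma)$ for $1\le\sigma\le w'$. It follows that
$\Lambda_D(x',w)\ge w'-1\ge w/2$, and that
$$
\Lambda_D(x',w)\ge(1-\eps/4)\Lambda_D(x,w)-e\ge(1+\eps/2)\sqrt{2we\tau}.
$$
Suppose that $q=\lceil4/\eps\rceil+2$ different $D$ occur in the same $J$, and
apply (\ref{disc}) at $x'$ to their product. The left side is at least
$(1-2/q)(1+\eps)\,2q^2e\tau$, which exceeds $2q^2e\tau$. The right side is at
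most $2q^2e\tau$. This is a contradiction.

So fewer than $q$ polynomials occur in each $J$, and the points $x$ in question
lie within $2^{1-w}$ of their roots. The triple $(e,\tau,w)$ therefore
contributes measure $\ll N2^{-\eps w/4}$. Since $\log N\le\sqrt t$, summing gives
$$
|\cE|\ll N^2t\,2^{-\eps\omega/4},\qquad\text{whence }|\cE|\le Q^{-3}.
$$

{\it Step 3: general polynomials.} Take $u=1$ and
$$
w_0=\lceil\eps^2Q\rceil,\qquad a_0=(1+4\eps)\sqrt{2w_0Q},\qquad
K_0=\lceil(a_0+\Delta)/w_0\rceil .
$$
Then the first alternative in (iii) holds. With $b=a_0+\Delta$, the sum in (i)
is at most $b+b^2/2w_0\le(1+C\eps)Q$. It remains to prove (ii).

Let $x\notin\cE$ and $V\in\cV$. Factor $V$ as a constant times a product of
primitive irreducible polynomials $D_j$, with parameters $e_j,\tau_j$. Then
$\sum e_j<N$ and $\sum\log M(D_j)\le t_1+\log N\le(1+2\eps)t$.

Suppose first that $\log M(D_j)\le\omega$, so that $\tau_j\ll\omega$. Put
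$\Lambda=\Lambda_{D_j}(x,w_0)$. The least integer $w\ge1$ with
$\Lambda_{D_j}(x,w)=\Lambda$ is at most $\Lambda+1$. As (\ref{exc}) fails for
this $w$, we have $\Lambda\le3\sqrt{(\Lambda+1)e_j\tau_j}+e_j\omega$. Hence
$\Lambda\ll e_j\omega$.

For the other factors $\tau_j\le(1+\eps)\log M(D_j)$, and we use the failure of
(\ref{exc}) at $w=w_0$. Adding up and applying the Cauchy--Schwarz inequality,
we find
$$
\Lambda_V(x,w_0)\le(1+3\eps)\sqrt{2w_0Q}+O(N\omega).
$$
By Jensen's formula the mean of $\log|V|$ on the circle $|z-x|=2^{-w_0}$ is at
least $-\Lambda_V(x,w_0)-N\sigma_0$. On that circle
$|V|\le N2^{-\ell_V(x,w_0)}$. Since $N\omega=Qt^{-1/3}$, we conclude that
$\ell_V(x,w_0)\le a_0$. By (\ref{cauchy}), $iw_0-\log|V^{[i]}(x)|>a_0$ for all
$i\ge K_0$. So the minimum defining $\ell_V(x,w_0)$ is attained at some $i<K_0$,
which is (ii).
\end{proof}

\mysection{Proof of Theorem~\ref{t2}}\label{s8}
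We keep the notation of \S\ref{s7}, and show that the set of $x\in I$ for which
(\ref{sys}) is soluble with $H=2^t$ has measure $\ll Q^{-2}$. As
$\sum_{N,t}(Nt)^{-2}$ converges, this proves the theorem. We shall use freely
that $K_0\ll\log^2Q$ and $L\asymp Q^{1/2}$.

\smallskip
{\it Step 1: the scales.} Starting from Lemma~\ref{l3}, define
$$
w_{s+1}=w_s+L,\qquad a_{s+1}=a_s+\frac{K_s-1}2L,\qquad
K_s=\min\Big(K_0,\Big\lceil\frac{a_s+\Delta}{w_s}\Big\rceil\Big).
$$
Let $S\le Q/L$ be the last index with $w_S\le\theta Q$; here we assume, as we
may, that $\theta<1/2$. Since $K_s-1<(a_s+\Delta)/w_s$, the ratio
$(a_s+\Delta)/w_s$ does not increase with $s$. Neither does $K_s$.

The sum $\Sigma_s=\sum_{i<K_s}(a_s+\Delta-iw_s)$ has positive terms. In passing
from $s$ to $s+1$ it changes only through the deletion of terms, and each
deleted term is at least $-K_0L$. Hence
$\Sigma_s\le\Sigma_0+K_0^2L\le(1+C\eps)Q$. Also
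$\Sigma_s\ge2(a_s+\Delta)-w_s$; when $K_s=1$ this holds because
$a_s+\Delta\le w_s$. Thus $2a_S\le(1+\theta+C\eps)Q$.

If $V$ solves (\ref{sys}) at $x$, then (\ref{cauchy}) gives
$\ell_V(x,w_S)\ge2w_S-t_1-3c\ge(2\theta-\eps)Q$. Now $2\theta>(1+\theta)/2$,
because $\theta>1/3$. So for small $\eps$ every solution satisfies
\begin{equation}\label{end}
\ell_V(x,w_S)>(1+\eps)a_S .
\end{equation}

\smallskip
{\it Step 2: the entropy persists.} Let $\mathcal S$ be the set of polynomials
of degree $<N$ with coefficients in $\{0,\dots,2^{t_1}-1\}$, and let $P$ be
uniformly distributed on $\mathcal S$. Put
$$
\pi_{s,x}V=\big(2^{a_s-iw_s}V^{[i]}(x)\big)_{i<K_s},\qquad
e_s(x)=\Ent(\pi_{s,x}P).
$$
By Lemma~\ref{l3}(ii), $e_0(x)=Nt_1$ for $x\in I^*\setminus\cE$. We claim that
\begin{equation}\label{Es}
\cE_s=\{x\in I:e_s(x)<Nt_1-Q^{6/7}\}\quad\text{has measure}\quad\ll Q^{-3}
\qquad(0\le s\le S).
\end{equation}

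Let $x_0$ be uniform on $[\xi,\max I]$, and put $x_{s+1}=x_s+2^{-w_s}y_s$, where
the $y_s$ are independent with laws $\mu_{K_s,T}$. The total displacement is at
most $4K_0^32^{-w_0}$. So every $x_s$ lies in $I^*$, and its law has density at
least $1$ on $I$.

Consider one step, and write $K,w,a,y$ for $K_s,w_s,a_s,y_s$. For
$V\in\cV\cup\{0\}$ decompose
$V(x_s+2^{-w}Z)=\widetilde V(Z)+\widehat V(Z)$, where $\widetilde V$ collects
the terms of degree $<K$. Define
$$
\widetilde\pi V=\big(2^{a_{s+1}-iL}\,\widetilde V^{[i]}(y)\big)_{i<K},\qquad
D_s=\Ent(\widetilde\pi P)-e_s(x_s).
$$
We have $\pi_{s,x_s}V=2^a\widetilde V$, so Lemma~\ref{l2} shows that the mean of
$D_s$ over $y$ is at least $-K_0^CT^2$. Translation by $\pm y$ has norm at most
$2^L$ on polynomials of degree $<K$. Hence the linear map taking
$\pi_{s,x_s}V$ to $\widetilde\pi V$ and its inverse both have norm at most
$2^{KL}$. By (\ref{comp}), $|D_s|\le2K_0^2L$.

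Next we compare $\widetilde\pi$ with $\pi_{s+1,x_{s+1}}$. We have
\begin{equation}\label{tail}
\sup_{|Z|\le\rho}|\widehat V(Z)|\le2^{-a-KL}+2^{-2KL}\|\widetilde V\| .
\end{equation}
Indeed, if $Kw\ge a+\Delta$, then by (\ref{cauchy}) the left side is at most
$2^{t_1-Kw+KL}\le2^{-a-KL}$. Otherwise $K=K_0$ and $K_0w_0<a_0+\Delta$, and
Lemma~\ref{l3}(iii) applies.

By Cauchy's estimate, the right side of (\ref{tail}) also bounds every
$|\widehat V^{[i]}(y)|$. Moreover
$\|\widetilde\pi V\|\ge2^{a_{s+1}-KL}\|\widetilde V\|$. So the vector
$$
\big(2^{a_{s+1}-iw_{s+1}}V^{[i]}(x_{s+1})\big)_{i<K}
$$
differs from $\widetilde\pi V$ by at most $1+\frac12\|\widetilde\pi V\|$. Its
first $K_{s+1}$ coordinates form $\pi_{s+1,x_{s+1}}V$. Any remaining coordinate
has $iw_{s+1}\ge a_{s+1}+\Delta$, and so has modulus at most $1$ by
(\ref{cauchy}). Consequently $\|\pi_{s+1,x_{s+1}}V\|\le1$ implies
$\|\widetilde\pi V\|\le4$. Applying this to differences of elements of
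$\mathcal S$ and using (\ref{comp}), we get
$$
e_{s+1}(x_{s+1})\ge e_s(x_s)+D_s-3K_0 .
$$

Over at most $Q/L$ steps, the conditional means of the $D_s$ and the terms
$3K_0$ account for a loss $\ll K_0^CQ^{5/6}$. By Azuma's inequality, the
deviations of the $D_s$ from their conditional means add up to less than
$-Q^{5/6}$ with probability at most
$\exp(-Q^{2/3}/(32K_0^4L))\le Q^{-3}$. Also $x_0\in\cE$ has probability
$\ll Q^{-3}$. This proves (\ref{Es}).

\smallskip
{\it Step 3: few polynomials are small.} Let $x\in I\setminus\cE_s$ and
$$
\mathcal A_s(x)=\{V\in\cB(N,2^t):\|\pi_{s,x}V\|\le1\}.
$$
The vector $\lfloor\pi_{s,x}P\rfloor$ takes at least $2^{Nt_1-Q^{6/7}}$ values.
Keep the values in the most popular class modulo $4$, and choose one
$P\in\mathcal S$ for each of them. The corresponding translates
$P+\mathcal A_s(x)$ are disjoint, and they lie in a box with
$(2^{t_1}+2^{t+1})^N$ elements. Therefore
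\begin{equation}\label{few}
\log\#\mathcal A_s(x)\le Q^{6/7}+2K_0+3N2^{-\eps t}\le\eps w_0/8 .
\end{equation}
The last inequality holds because $w_0\gg Q/\log^4Q$ and $w_0\gg N/t$.

\smallskip
{\it Step 4: from few to none.} Let $V$ solve (\ref{sys}) at a point
$x\in I\setminus\cE$, and write $\ell(w)=\ell_V(x,w)$. By Lemma~\ref{l3}(ii),
$\ell(w_0)\le a_0$, and by (\ref{cauchy}), $\ell(c)\ge-t_1-c$. By concavity, the
slope of $\ell$ on $[w_0,\infty)$ is at most $2a_0/w_0$.

In view of (\ref{end}) there is a first index $s\le S$ with
$\ell(w_s)>(1+\eps)a_s$. The slope bound gives $w_s-w_0>\eps w_0/2$. Put
$g=\lfloor\eps w_0/4L\rfloor$ and $s'=s-g\ge0$. Then
$$
\ell(w_{s'})\ge\ell(w_s)-\eps a_0/2\ge a_{s'}+\eps a_0/2 .
$$
If $|x'-x|\le2^{-w_{s'}-1}$, Taylor's formula gives
$2^{-iw_{s'}}|V^{[i]}(x')|\le2^{i+1-\ell(w_{s'})}$. Since $K_0\le\eps a_0/2$, it
follows that
\begin{equation}\label{near}
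V\in\mathcal A_{s'}(x')\qquad\text{whenever }|x'-x|\le2^{-w_{s'}-1}.
\end{equation}

The minimality of $s$ gives $\ell(w_{s-1})<\ell(w_s)\le-\log|V(x)|$. So
$|V^{[i]}(x)|2^{-iw_{s-1}}>|V(x)|$ for some $i\ge1$. If $\delta>0$ is the
distance from $x$ to the nearest root of $V$, then
$|V^{[i]}(x)|\le(N/\delta)^i|V(x)|$. Hence $x$ lies within $N2^{-w_{s-1}}$ of a
root of $V$.

Now fix $s$, and divide $I$ into at most $2^{w_{s'}+2}$ intervals of length at
most $2^{-w_{s'}-1}$. Those contained in $\cE_{s'}$ have total measure
$\ll Q^{-3}$ by (\ref{Es}). Each of the others contains a point
$x'\notin\cE_{s'}$. By (\ref{near}) and (\ref{few}), the points $x$ of that
interval which lead to the index $s$ lie within $N2^{-w_{s-1}}$ of the roots of
at most $2^{\eps w_0/8}$ non-zero polynomials. Over all these intervals, such
points have measure at most
$$
2^{w_{s'}+2}\cdot2^{\eps w_0/8}\cdot2N^2\,2^{-w_{s-1}}
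\le8N^2\,2^{2L-\eps w_0/8}\le Q^{-3}.
$$
Summing over $s\le S\le Q$ and adding $|\cE|$ gives the required bound
$\ll Q^{-2}$. This proves Theorem~\ref{t2}, and with it Theorem~\ref{t1}.

\mysection{Concluding remarks}
Three natural questions are not answered here.

\smallskip
{\textsf{Small heights.}} For $H<H_0$ we obtain only the bound $C_1^{-n}$ of the
Corollary, and not the exact criterion. Large heights are used in
Lemma~\ref{l3}, and to absorb the factors exponential in the degree that arise
in Lemma~\ref{l1} and in (\ref{few}). It would be interesting to know whether
$H_0=1$ is admissible for $1/2<|x|<1$.

\smallskip
{\textsf{Divergence.}} Suppose that $\Psi$ is monotonic in $H$ and that
(\ref{sum}) diverges, although it converges for each fixed $n$. One expects
solutions of unbounded height for almost all $x$, at least when the divergence
comes from large heights. The box principle falls short of this by a factor
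exponential in $n$.

\smallskip
{\textsf{The Duffin--Schaeffer problem for polynomials.}} The divergence problem
for fixed $n\ge2$ and non-monotonic error functions, posed in \cite{Ber05}, is
not settled by the present method.

\end{document}
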